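\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{The}{Theorem}[section]
\newtheorem{lem}[The]{Lemma}
\newtheorem{prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\title{\normalsize\textbf{THE FISHER--STAUFFER SCALING LAW FOR GAUSSIAN FREE FIELD\\ PERCOLATION IN DIMENSIONS THREE, FOUR AND FIVE}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cluster size distribution for the excursion sets of the Gaussian free field on the metric graph of $\Z^d$, $d\in\{3,4,5\}$. We prove that the cluster of the origin above level $a$ has exactly $n$ vertices with probability $n^{-\frac{2d}{d+2}}\big(f(an^{\frac{d-2}{d+2}})+o(1)\big)$, uniformly in $a\in\R$, for a positive continuous function $f$ whose stretched exponential decay we identify. This establishes the Fisher--Stauffer scaling hypothesis for this model. In particular, the critical probability on $\Z^3$ is asymptotic to a multiple of $n^{-6/5}$. We also bound all discrete derivatives of the distribution and determine the singularity of the free energy, which on $\Z^3$ is five but not six times differentiable at the critical point.
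\end{abstract}

\section{Introduction}

The scaling theory of percolation is built on an ansatz for the sizes of clusters. It goes back to Fisher \cite{Fi} and Stauffer \cite{St}, see also \cite[Chapter 9]{Gr}. The ansatz states that, at signed distance $a$ from the critical point, the cluster of the origin has exactly $n$ vertices with probability close to $n^{1-\tau}f(an^\sigma)$, for two exponents $\tau,\sigma$ and a scaling function $f$. The thermodynamic exponents and the relations between them are traditionally derived from this formula. Rigorous work mostly concerns tail probabilities instead, because having exactly $n$ vertices is an event which is neither monotone nor stable under coarse-graining. A classical exception is the theorem of Hara and Slade \cite{HS} on critical Bernoulli percolation in high dimensions.

In this article we prove the ansatz for the percolation model attached to the Gaussian free field on the metric graph, in all transient dimensions below six. This model was introduced by Lupu \cite{Lu}. Several of its critical exponents have since been determined \cite{DW,DPR2,DPR3,DPR4,CD1,DPR5}, and its critical clusters were recently shown to have a scaling limit \cite{CD2}.

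We always assume that $d\in\{3,4,5\}$, and abbreviate
\begin{equation}\label{eq:exp}
\nu=d-2,\qquad d_f=\frac{d+2}{2},\qquad \sigma=\frac{d-2}{d+2},
\end{equation}
so that $\nu/2=\sigma d_f=d-d_f=d_f-2$. Let $g$ be the Green's function of simple random walk on $\Z^d$, and let $\varphi$ be the centered Gaussian field with covariance $g$ under $\mathbb P$. Given $\varphi$ and $a\in\R$, open each edge $\{x,y\}$ independently with probability $1-\exp\{-d^{-1}(\varphi_x-a)_+(\varphi_y-a)_+\}$. Let $\cK^a\subset\Z^d$ be the open cluster of the origin, with $\cK^a=\emptyset$ if $\varphi_0<a$. The critical level is $a=0$ \cite{Lu,DPR1}. Our object of study is
\[
p_a(n)=\mathbb P(|\cK^a|=n),\qquad n\ge1 .
\]

The known estimates on the law of $|\cK^a|$ concern its tail. Drewitz, Pr\'evost and Rodriguez \cite[Theorems 1.1 and 1.3]{DPR5} proved that, for all $n\geq1$ and $|a|\le1$,
\begin{gather}
cn^{-\sigma}\le \mathbb P(|\cK^0|\ge n)\le Cn^{-\sigma},\label{eq:tail}\\
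\mathbb P(n\le|\cK^a|<\infty)\ge cn^{-\sigma}\exp\big\{-C|an^\sigma|^{\frac{d+2}{d}}\big\};\label{eq:tailLB}
\end{gather}
see also Cai and Ding \cite{CD3} for \eqref{eq:tail}. These bounds do not prevent $p_0(n)$ from oscillating by powers of $n$, and we are not aware of a pointwise estimate of the right order for this model, even at $a=0$. Our first result gives the exact asymptotics throughout the critical window.

\begin{The}\label{T:scaling}
There is an even continuous function $f:\R\to(0,\infty)$, non-increasing on $[0,\infty)$, such that
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\ \sup_{a\in\R}\big|n^{1+\sigma}p_a(n)-f(an^\sigma)\big|=0 .
\end{equation}
Moreover, for all $z\in\R$,
\begin{equation}\label{eq:fbounds}
c\exp\big\{-C|z|^{\frac{d+2}{d}}\big\}\le f(z)\le C\exp\big\{-c|z|^{\frac{d+2}{d}}\big\}.
\end{equation}
\end{The}

In particular $p_0(n)\sim f(0)n^{-1-\sigma}$. Thus Fisher's exponent exists in its original, pointwise sense. Its value is $\tau=2+\sigma$, that is $\frac{11}5$, $\frac73$ and $\frac{17}7$ for $d=3,4,5$.

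Our second result is not asymptotic. It says that $p_a$ is smooth at scale $n$, and it is the main step towards Theorem~\ref{T:scaling}. Let $\Delta p(n)=p(n+1)-p(n)$.

\begin{The}\label{T:smooth}
For each integer $j\ge0$ there is $C(j)<\infty$ such that, for all $a\in\R$ and $n\ge1$,
\begin{equation}\label{eq:smooth}
|\Delta^jp_a(n)|\le C(j)\,n^{-1-\sigma-j}\exp\big\{-c|an^\sigma|^{\frac{d+2}{d}}\big\}.
\end{equation}
\end{The}

Together, the two theorems give $p_0(n+1)/p_0(n)=1+O(1/n)$. They also allow one to sum \eqref{eq:main} by dominated convergence. For instance, for every real $k>\sigma$,
\[
\sum_{n\ge1}n^kp_a(n)\sim|a|^{1-k/\sigma}\int_0^\infty x^{k-1-\sigma}f(x^\sigma)\,dx\qquad\text{as }a\to0 .
\]
The value $k=-1$ corresponds to the number of clusters per vertex, or free energy, $\kappa(a)=\sum_{n\ge1}p_a(n)/n$. Its singularity is hidden behind a regular part, and it is logarithmically enhanced in dimensions three and four.

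\begin{Cor}\label{C:free}
There is an even polynomial $P$ such that, for $0<|a|\le\frac12$,
\begin{equation}\label{eq:free}
|\kappa(a)-P(a)|\asymp
\begin{cases}
a^6\log(1/|a|)&\text{if }d=3,\\
a^4\log(1/|a|)&\text{if }d=4,\\
|a|^{10/3}&\text{if }d=5.
\end{cases}
\end{equation}
For integer $j$, the function $\kappa$ is of class $C^j$ if $j<\frac{2d}{d-2}$, and it is not $j$ times differentiable at $0$ otherwise.
\end{Cor}

The specific heat exponent is therefore $2-\frac{2d}{d-2}$. This is the value predicted by hyperscaling, cf.\ \cite[Table 1]{DPR2}.

We now describe the proofs, which use the representation of clusters by a loop soup. To prove Theorem~\ref{T:smooth}, we bound the characteristic function of the volume at frequency $\theta$ by finding many \emph{leaves}. These are loops whose only effect is to attach a dangling piece with about $1/|\theta|$ vertices, and they can be switched on and off independently. To find them, we show that a cluster of large volume has large capacity (Lemma~\ref{L:volcap}), and that one can graft a leaf in many places onto any cluster of large capacity (Lemma~\ref{L:graft}). The deduction that leaves are abundant is a multi-scale version of the pattern theorems of Kesten \cite{Ke} and Madras \cite{Ma}. Conditionally independent contributions were used for anti-concentration of planar cluster sizes by J\'arai \cite{Ja} and by van den Berg and Conijn \cite{BC}.

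Theorem~\ref{T:smooth} reduces \eqref{eq:main} to a weak limit theorem for the volume and capacity of the critical cluster. The distribution of volume in space converges because the $k$-point functions do \cite{CD2}. The difficulty is that capacity need not be a continuous function of this distribution. We show that it is asymptotically so, because a random walk which comes close to a large cluster hits it. Here we use a volume estimate from \cite{DPR6} and the obstacle method of \cite{DPR3}. The recent preprints \cite{CD2,DPR6} enter only through \eqref{eq:kpoint} and \eqref{eq:macro} below, and they are not needed for Theorem~\ref{T:smooth} or Corollary~\ref{C:free}.

The article is organized as follows. Section~\ref{S:pre} fixes notation and recalls facts on loop soups. Section~\ref{S:loops} relates the volume and the capacity of clusters. Theorem~\ref{T:smooth} is proved in Section~\ref{S:smooth}, and Theorem~\ref{T:scaling} and Corollary~\ref{C:free} in Section~\ref{S:scaling}.

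Constants $c,C\in(0,\infty)$ depend only on $d$ unless indicated, and may change between occurrences. Constants with a numerical subscript are fixed. We write $x\asymp y$ for $cy\le x\le Cy$.

\section{Preliminaries}\label{S:pre}

We view the metric graph $\widetilde\Z^d$ as the union in $\R^d$ of the edges of $\Z^d$. Distances refer to the sup norm, and $B(x,r)$ is the closed ball in $\R^d$. For $A\subset\R^d$, we write $|A|$ for the cardinality and $\capa(A)$ for the random walk capacity of $A\cap\Z^d$, and $A^+$ for the closed $1$-neighborhood of $A$. Let $P_x$ be the law of simple random walk, and let $H_A$ and $T_A$ be the entrance time in and exit time from $A$. We use standard properties of $g$ and of capacity freely, see \cite{LL}. Among them are subadditivity, $\capa(B(x,r))\le Cr^\nu$ for $r\geq1$, and
\begin{equation}\label{eq:hit}
P_x\big(H_A<T_{B(z,2s)}\big)\ge cs^{-\nu}\capa(A)\qquad\text{for }A\subset B(z,s),\ x\in B(z,s)\cap\Z^d,\ s\ge C.
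\end{equation}

Let $\mu$ be the loop measure of the diffusion on $\widetilde\Z^d$. Under $\Q$, with expectation $\E$, let $\cL$ be the Poisson process of loops with intensity $\mu/2$, see \cite{Lu}. Set operations on loops refer to their ranges. A cluster of a collection of loops is the union of a maximal family of loops linked by finite chains of intersecting loops. Almost surely each vertex $x$ lies on arbitrarily small loops, and hence in a cluster $\cC_x$ of $\cL$. We set $\cC=\cC_0$ and write $\leftrightarrow$ for connection by a cluster. For $O\subset\widetilde\Z^d$ open, $\cL_O$ denotes the loops contained in $O$, and $g_O$ is the Green's function killed outside $O$.

We use the Harris inequality and the Mecke formula for Poisson processes \cite{LP}, together with the following facts from \cite{Lu}. If one multiplies the square root of twice the occupation field of $\cL$ by an independent fair sign on each cluster, one obtains the free field, and the clusters are its sign components. They are bounded, and
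\begin{equation}\label{eq:lupu}
\Q(x\leftrightarrow y\text{ in }\cL_O)=\frac2\pi\arcsin\frac{g_O(x,y)}{\sqrt{g_O(x,x)g_O(y,y)}} .
\end{equation}
We also use the Markov property: given the clusters of finitely many vertices and their loops, the remaining loops form a loop soup in the complement of the closure of these clusters.

By \cite{CD1}, see also \cite{DPR4} for the one-arm bound in $d=3$,
\begin{equation}\label{eq:cross}
\Q\big(B(0,r)\leftrightarrow B(0,R)^{\mathsf c}\big)\le C(r/R)^{\nu/2},\qquad 1\le r\le R.
\end{equation}
Let $\Theta$ be the capacity of $\cC$ as a subset of the metric graph. It satisfies $\capa(\cC)\le \Theta\le\capa(\cC^+)$, and \eqref{eq:cross} gives $\Q(\Theta\ge t)\le Ct^{-1/2}$. By \cite[Theorem 1.1 and Lemma 4.3]{DPR1}, see also \cite[(5.1)]{DPR3}, for all $a\in\R$ and $n\ge1$,
\begin{equation}\label{eq:tilt}
p_a(n)=\tfrac12\,\E\big[e^{-a^2\Theta/2};\,|\cC|=n\big].
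\end{equation}
Here $e^{-a^2\Theta/2}$ is the conditional probability that $\cC$ is avoided by an independent interlacement set $\mathcal I\subset\widetilde\Z^d$ at level $a^2/2$. In particular, \eqref{eq:tail} also holds for $|\cC|$.

We need two bounds on $\mu$. For $r\ge C$ and $A\subset \widetilde\Z^d\cap B(x,r)$,
\begin{equation}\label{eq:muUB}
\mu\big(\gamma\cap A\ne\emptyset,\ \diam\gamma\ge r/10\big)\le Cr^{-\nu}\capa(A^+).
\end{equation}
This follows from \cite[Lemma 3.1]{DPR3}, see also \cite{CS}, by covering $A^+$ with boundedly many balls of radius $cr$. Next, let $U\subset\Z^d$ be finite, and let $g_U$ be the Green's function of the walk killed outside $U$. For disjoint $A_1,A_2\subset U$,
\begin{equation}\label{eq:muLB}
\mu\big(\gamma\cap\Z^d\subset U,\ \gamma\text{ visits }A_1\text{ and }A_2\big)\ge\capa(A_1)\capa(A_2)\min_{A_1\times A_2}g_U^2 .
\end{equation}
Indeed, let $G_{ij}$ be the restriction of $g_U$ to $A_i\times A_j$, and let $W=G_{11}^{-1/2}G_{12}G_{22}^{-1/2}$. By the determinant formula \cite[Chapter 4]{LJ}, the left-hand side equals $-\log\det(I-WW^*)\ge\|W\|^2$. The equilibrium measures $e_i$ of $A_i$ satisfy $\langle e_i,G_{ii}e_i\rangle\le\capa(A_i)$. Testing $W$ against the vectors $G_{ii}^{1/2}e_i$ gives \eqref{eq:muLB}.

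\section{Volume and capacity of loop clusters}\label{S:loops}

We begin with a moment bound. The use of moments of the free field to control clusters goes back to Werner \cite{We}. For a ball $b=B(x,s)$, let $S_b=\sum_K|K\cap b|^2$, where $K$ ranges over the clusters of $\cL$. Note that $S_b$ decreases when $\cL$ is replaced by $\cL_O$.

\begin{lem}\label{L:mom}
For all $k\geq1$ and $x_1,\dots,x_{2k}\in\Z^d$,
\begin{equation}\label{eq:wick}
\Q(x_{2i-1}\leftrightarrow x_{2i}\text{ for all }i\le k)\le C^k\,\E[\varphi_{x_1}\cdots\varphi_{x_{2k}}].
\end{equation}
For $s\ge1$ one has $\E[\exp(cS_b/s^{d+2})]\le2$. Hence, for $\cL$ and for every $\cL_O$,
\begin{equation}\label{eq:count}
\E\,\#\{K:|K\cap b|>ts^{d_f}\}\le Ct^{-2}e^{-ct^2},\qquad t>0 .
\end{equation}
\end{lem}

\begin{proof}
Given $\cL$, the product of the signs at the $x_i$ has mean $0$ or $1$, and it has mean $1$ on the event $F$ in \eqref{eq:wick}. Thus $\E[\prod_i\varphi_{x_i}]\ge\E[\prod_i|\varphi_{x_i}|;F]$. All factors on the right are increasing in $\cL$, so \eqref{eq:wick} follows from the Harris inequality.

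The variance of $\sum_{x\in b}\varphi_x$ is at most $Cs^{d+2}$. Summing \eqref{eq:wick} over $b$ therefore gives $\E[S_b^k]\le(Cks^{d+2})^k$. Finally, the number in \eqref{eq:count} is at most $t^{-2}s^{-d-2}S_b1\{S_b>t^2s^{d+2}\}$.
\end{proof}

Let $\beta=d_f-\frac14$. Since $d\le5$, we have $\beta>\nu$. Call a set $A$ \emph{$(n,\rho)$-regular} if $|A|\le n$ and $|A\cap B(x,s)|\le n(s/\rho)^\beta$ for all $x\in\Z^d$ and $s\in\{1,2,4,\dots\}$. Summing over dyadic shells, such a set satisfies $\sum_{y\in A\cap\Z^d}g(x,y)\le Cn\rho^{-\nu}$ for all $x$. The variational characterization of capacity then gives the Frostman-type bound
\begin{equation}\label{eq:frost}
\capa(A)\ge c\rho^\nu|A|/n .
\end{equation}
The next lemma shows that large volume forces large capacity. A statement of this kind with polynomial error is part of \cite[Theorem 1.1]{DPR6}.

\begin{lem}\label{L:volcap}
There is $c_1>0$ such that, for all $n,t\ge1$ and with $R=n^{1/d_f}$,
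\[
\Q\big(n/2\le|\cC|\le2n,\ \capa(\cC)\le c_1(R/t)^\nu\big)\le Cn^{-\sigma}\exp\{-ct^{d+2}\}.
\]
\end{lem}

\begin{proof}
Let $\rho=R/t$. By \eqref{eq:frost}, it suffices to bound the probability that $|\cC|\le2n$ and $\cC$ is not $(2n,\rho)$-regular. On this event there are a dyadic $s\le\rho$ and at least $s^d$ vertices $x$ such that
\[
|\cC\cap B(x,2s)|>n(s/\rho)^\beta=t^{d_f}(\rho/s)^{1/4}s^{d_f}.
\]
By translation invariance, the expected number of such $x$ on $\{|\cC|\le2n\}$ is at most $2n$ times the expected number of clusters having this many vertices in $B(0,2s)$. By \eqref{eq:count}, the probability is thus at most
\[
Cn\sum_{s\le\rho}s^{-d}\exp\{-ct^{d+2}(\rho/s)^{1/2}\}\le CnR^{-d}t^d\exp\{-ct^{d+2}\}.
\]
Since $nR^{-d}=n^{-\sigma}$, the claim follows.
\end{proof}

We also need to produce clusters of typical size in the presence of a boundary with small capacity.

\begin{lem}\label{L:thick}
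There are $c_2>0$ and $C_1<\infty$ with the following property. Let $s\ge C$, $x\in\Z^d$, and let $O$ be open with $\capa\big((\widetilde\Z^d\setminus O)^+\cap B(x,2s)\big)\le c_2s^\nu$. Then, with probability at least $c_2$, all clusters of $\cL_O$ containing a vertex of $B(x,s)$ lie in $B(x,C_1s)$, and one of them satisfies $|K|\ge c_2s^{d_f}$ and $\capa(K)\ge c_2s^\nu$.
\end{lem}

\begin{proof}
Let $b=B(x,s)$, and let $F$ be the set of vertices in $(\widetilde\Z^d\setminus O)^+\cap B(x,2s)$. The function $g_O$ dominates the Green's function of the walk killed on $F$ and outside $B(x,2s)$. Also $\sum_{y\in b}P_y(H_F<\infty)\le Cs^2\capa(F)$. Hence, by \eqref{eq:lupu}, the variable $S_b$ for $\cL_O$ has mean at least
\[
c\sum_{y,y'\in b}g_O(y,y')\ge cs^{d+2}-Cs^4\capa(F)\ge c's^{d+2}
\]
if $c_2$ is small. By \eqref{eq:tail}, the clusters with $|K\cap b|\le\eps s^{d_f}$ contribute to this mean at most $|b|\,\E[|\cC|\wedge\eps s^{d_f}]\le C\eps^{1-\sigma}s^{d+2}$. Fix $\eps$ small. Since $\E[S_b^2]\le Cs^{2d+4}$, the Cauchy--Schwarz inequality shows that some cluster has $|K\cap b|>\eps s^{d_f}$ with probability at least $p=p(d)>0$.

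By \eqref{eq:cross}, for large $C_1$ the confinement fails with probability at most $p/3$. Next, apply \eqref{eq:count} to $b$ and, for each dyadic $s'\le s$, to $C(s/s')^d$ balls of radius $2s'$. This shows that $K\cap b$ is $(ts^{d_f},s)$-regular for every cluster $K$, except with probability at most
\[
C\sum_{s'\le s}(s/s')^d\exp\{-ct^2(s/s')^{1/2}\}.
\]
This is below $p/3$ for a large constant $t$, and we conclude by \eqref{eq:frost}.
\end{proof}

\section{Smoothness of the cluster size distribution}\label{S:smooth}

In this section we prove Theorem~\ref{T:smooth}. To each integer $m\ge1$ we attach a scale $r=r(m)\asymp m^{1/d_f}$, which is a multiple of $8$. It is specified in Lemma~\ref{L:graft}, along with two constants $c_3$ and $c_4$. Partition $\R^d$ into the cubes $\Lambda_y=y+[-r/2,r/2)^d$, $y\in r\Z^d$. Let $\Gamma_y$ be the set of loops which are contained in $\Lambda_y$ and have diameter at least $r/10$. By \eqref{eq:muUB}, $\mu(\Gamma_y)\le C$.

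Let $\omega$ be a collection of loops and $\gamma\in\omega\cap\Gamma_y$. Form the clusters of those loops of $\omega\setminus\Gamma_y$ which meet $\Lambda_y$. Call such a cluster \emph{inner} if it is contained in $\Lambda_y$, and \emph{outer} otherwise. We say that $\gamma$ is a \emph{leaf} of $\omega$ if the following two conditions hold:
\begin{itemize}
\item $\gamma$ meets exactly one outer cluster, denoted by $A_\gamma$;
\item the union $W_\gamma$ of $\gamma\setminus A_\gamma$ and of the inner clusters met by $\gamma$ avoids the origin and all other loops of $\omega\cap\Gamma_y$.
\end{itemize}
The cube $\Lambda_y$ is \emph{marked} if $\cL$ has a leaf $\gamma\in\Gamma_y$ with $\gamma\subset\cC$ and $c_3m\le|W_\gamma|\le m$. Whether this happens depends only on the loops of $\cC$ which meet $\Lambda_y$. Let $N$ be the number of marked cubes. The following estimate is the heart of the proof.

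\begin{prop}\label{P:leaves}
For all $m\ge1$ and $\Sigma\ge1$,
\[
\Q\big(N\le c\sqrt\Sigma,\ \capa(\cC)\ge\Sigma r^\nu\big)\le Cm^{-\sigma}\exp\{-c\sqrt\Sigma\}.
\]
\end{prop}

We postpone the proof and first derive Theorem~\ref{T:smooth}.

\begin{proof}[Proof of Theorem~\ref{T:smooth}]
Fix a smooth $\psi:\R\to[0,1]$ which is supported in $[\frac12,2]$ and equal to $1$ on $[\frac34,\frac54]$. For $|\theta|\le\pi$, let
\[
\Phi(\theta)=\E\big[e^{-a^2\Theta/2}\,\psi(|\cC|/n)\,e^{i\theta|\cC|}\big].
\]
Set $z=an^\sigma$ and $R=n^{1/d_f}$, so that $a^2R^\nu=z^2$. By \eqref{eq:tail} and Lemma~\ref{L:volcap} with $t=1\vee|z|^{1/d}$,
\begin{equation}\label{eq:Phi0}
|\Phi(\theta)|\le\Phi(0)\le Cn^{-\sigma}\big(e^{-cz^2t^{-\nu}}+e^{-ct^{d+2}}\big)\le Cn^{-\sigma}\exp\big\{-c|z|^{\frac{d+2}d}\big\}.
\end{equation}
We will show that, for every $k\geq 1$ and uniformly in $a$,
\begin{equation}\label{eq:Phi}
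|\Phi(\theta)|\le C(k)\,n^{-\sigma}(1+n|\theta|)^{-k}.
\end{equation}
This is enough. Indeed, for $n\ge4j$, Fourier inversion and \eqref{eq:tilt} give $|\Delta^jp_a(n)|\le\int_{-\pi}^\pi|\theta|^j|\Phi(\theta)|\,d\theta$. Bounding $|\Phi|$ by the geometric mean of \eqref{eq:Phi0} and \eqref{eq:Phi} with $k=2j+4$ yields \eqref{eq:smooth}. The case $n<4j$ follows from the case $j=0$.

To prove \eqref{eq:Phi}, we may assume that $\lambda=n|\theta|$ is large. We consider leaves for the parameter $m=1\vee\lfloor1/|\theta|\rfloor$. Note that $\frac12\le m|\theta|\le\pi$.

Let $\cL'$ be an independent Poisson process with intensity $\mu/2$ on $\bigcup_y\Gamma_y$, and let $\omega=\cL\cup\cL'$. Given $\omega$, its loops in $\bigcup_y\Gamma_y$ belong to $\cL$ independently with probability $\frac12$. Let $\cC_-$ be the cluster of the origin after all leaves of $\omega$ are removed from $\cL$. Let $\mathcal J$ be the set of leaves $\gamma$ of $\omega$ with $A_\gamma\subset\cC_-$.

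Each $A_\gamma$ is made of loops which are in no $\Gamma_y$. A loop of $\omega$ which meets $W_\gamma$ is either $\gamma$ or belongs to one of the inner clusters in $W_\gamma$. Hence the sets $W_\gamma$ are disjoint from each other, from the sets $A_{\gamma'}$ and from $\cC_-$. Moreover, a chain of loops which passes through $\gamma$ between two loops avoiding $W_\gamma$ can be rerouted through $A_\gamma$. It follows that
\begin{equation}\label{eq:decomp}
\cC=\cC_-\sqcup\bigsqcup_{\gamma\in\mathcal J\cap\cL}W_\gamma .
\end{equation}
The objects $\cC_-$, $\mathcal J$ and $W_\gamma$ do not depend on which leaves of $\omega$ belong to $\cL$.

Let $\mathcal J'=\{\gamma\in\mathcal J:c_3m\le|W_\gamma|\le m\}$ and $\ell=\lceil\log^2\lambda\rceil$. Each marked cube $\Lambda_y$ with $\cL'\cap\Gamma_y=\emptyset$ contributes an element to $\mathcal J'$. So, given $\cL$, the cardinality of $\mathcal J'$ dominates a binomial variable with parameters $N$ and $c$. Apply Lemma~\ref{L:volcap} with $t=\lambda^{1/(d+2)}$. As $r\asymp R/t^2$, we can combine it with Proposition~\ref{P:leaves} for $\Sigma=ct^\nu=c\lambda^\sigma$. This gives
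\begin{equation}\label{eq:few}
\Q\big(n/2\le|\cC|\le2n,\ \#\mathcal J'<\ell\big)\le Cn^{-\sigma}\lambda^\sigma\exp\{-c\lambda^{\sigma/2}\}.
\end{equation}

In the definition of $\Phi$, replace $e^{-a^2\Theta/2}$ by $1\{\cC\cap\mathcal I=\emptyset\}$. On the event $\#\mathcal J'\ge\ell$, select $\ell$ elements of $\mathcal J'$ by a fixed rule. Condition on $\mathcal I$, on $\omega$, and on the membership in $\cL$ of all other loops. By \eqref{eq:decomp},
\[
|\cC|=V+\sum_{h\le\ell}\eps_hv_h,\qquad 1\{\cC\cap\mathcal I=\emptyset\}=\chi_0\prod_{h:\,\eps_h=1}\chi_h .
\]
Here the $\eps_h$ are independent and uniform in $\{0,1\}$, while $V$, $v_h\in[c_3m,m]$ and $\chi_h\in\{0,1\}$ are fixed. If $|\theta'-\theta|\le|\theta|/2$, then $|\theta'|v_h\in[c_3/4,3\pi/2]$. The conditional mean of $1\{\cC\cap\mathcal I=\emptyset\}e^{i\theta'|\cC|}$ therefore has modulus at most
\[
\prod_{h\le\ell}\tfrac12\big|1+\chi_he^{i\theta'v_h}\big|\le(1-c)^\ell .
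\]
Write $\psi(x)=\int\widehat\psi(s)e^{isx}ds$ with $\widehat\psi$ rapidly decreasing, and split the integral at $|s|=\lambda/2$. This shows that the conditional mean of $1\{\cC\cap\mathcal I=\emptyset\}\psi(|\cC|/n)e^{i\theta|\cC|}$ is bounded by $C(k)\lambda^{-k}$. It vanishes unless $V\ge n/2-\ell m\ge n/4$, which has probability at most $Cn^{-\sigma}$ by \eqref{eq:tail}. Together with \eqref{eq:few}, this proves \eqref{eq:Phi}.
\end{proof}

We turn to Proposition~\ref{P:leaves}. For $x\in r\Z^d$, let $h_x=r^{-\nu}\capa(\cC\cap\Lambda_x)$, and note that $h_x\le C$. For given $\Sigma\ge1$, let
\[
E_k=\{N\le k,\ \capa(\cC)\ge\Sigma r^\nu\}.
\]
The next lemma bounds the cost of grafting a leaf into a cube in which $\cC$ has small capacity.

\begin{lem}\label{L:graft}
One can choose $c_3,c_4>0$ and $r(m)\asymp m^{1/d_f}$ such that the following holds. For all $m,\Sigma\ge1$, $k\ge0$, $x\in r\Z^d$ and $y=x+re$ with $e$ a coordinate vector,
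\[
\E\big[h_x;\,h_y\le c_4,\,E_k\big]\le C\,\Q\big(E_{k+7^d},\ \Lambda_y\text{ is marked}\big).
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{P:leaves}]
Call $x\in r\Z^d$ \emph{heavy} if $h_x>c_4$, and let $H$ be the number of heavy points. Let $Z$ be the sum of $h_x$ over the pairs $(x,y)$ such that $y\in\{x+re_1,x+re_2\}$ and $y$ is not heavy. If $\capa(\cC)\ge\Sigma r^\nu$, then subadditivity gives $\Sigma\le\sum_xh_x\le Z+CH$.

Let $n_i$ be the number of lines parallel to $e_i$ which contain a heavy point. Then $H\le n_1n_2$. The last heavy point on each such line contributes at least $c_4$ to $Z$, so $Z\ge c_4\sqrt H$. Thus $\Sigma\le Z+CZ^2$, that is, $Z\ge c\sqrt\Sigma$.

Summing Lemma~\ref{L:graft} over all pairs $(x,y)$ now yields
\[
\sqrt\Sigma\;\Q(E_k)\le C(k+7^d)\,\Q(E_{k+7^d}).
\]
Hence $\Q(E_k)\le\frac12\Q(E_{k+7^d})$ as long as $k+7^d\le c'\sqrt\Sigma$. We iterate this from $k=\lfloor c'\sqrt\Sigma/2\rfloor$, and bound the last term by $\Q(\Theta\ge r^\nu)\le Cm^{-\sigma}$.
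\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:graft}]
We will add two loops to the soup. The first attaches a new cluster to $\cC$, and the second hangs a leaf on that cluster without touching $\cC$.

For a configuration $\omega$, let $\cC$ be the cluster of the origin, and call the other clusters \emph{fresh}. A triple $(\omega,\gamma_1,\gamma_2)$ with $\gamma_1,\gamma_2\notin\omega$ is \emph{admissible} if:
\begin{itemize}
\item[(a)] $h_y\le c_4$, and all fresh clusters meeting $B(x,2r)$ have diameter at most $r/50$;
\item[(b)] $\gamma_1\subset B(x,2r)$ visits a vertex of $\cC\cap\Lambda_x$, and $\gamma_2\in\Gamma_y$ is contained in $B(y,r/3)\setminus\cC$;
\item[(c)] some fresh cluster $K_1$ with $\capa(K_1)>c_4r^\nu$ meets both $\gamma_1$ and $\gamma_2$;
\item[(d)] the fresh clusters which meet $\gamma_2$ but not $\gamma_1$ contain between $c_3m$ and $m$ vertices in total.
\end{itemize}

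Consider such a triple, and let $\omega'=\omega\cup\{\gamma_1,\gamma_2\}$. The fresh clusters met by $\gamma_2$ lie in $\Lambda_y$ and contain no loop of $\Gamma_y$. In $\omega'$, those which meet $\gamma_1$ join the outer cluster containing $\gamma_1$, and the others are inner. The loop $\gamma_2$ meets no other outer cluster, since it avoids $\cC$. By (a), the other loops of $\omega'\cap\Gamma_y$ lie in $\cC$, as does the origin. So $\gamma_2$ is a leaf of $\omega'$, and $\Lambda_y$ is marked in $\omega'$ by (d). The cluster of the origin only gains loops contained in $B(x,3r)$, a ball which meets $7^d$ cubes. Therefore $\omega\in E_k$ implies $\omega'\in E_{k+7^d}$.

Next, $\omega'$ determines the triple. Indeed, let $(\tilde\omega,\tilde\gamma_1,\tilde\gamma_2)$ be another admissible triple leading to $\omega'$. By (c) for the first triple and (a) for the second, some vertex $z\in K_1$ lies in a fresh cluster $\tilde K$ of $\tilde\omega$. Both $K_1$ and $\tilde K$ have diameter at most $r/50$, whereas each of the four added loops has larger diameter. Hence $K_1=\tilde K$. Since $\gamma_1$ and $\gamma_2$ meet $\tilde K$, they are not in $\tilde\omega$. So the two pairs of loops coincide, and they come in the same order because $\gamma_1\notin\Gamma_y$.

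The event $E_k$ is determined by the loops of $\cC$. In view of the last two paragraphs and the Mecke formula, it remains to show that, on $\{h_y\le c_4\}$,
\begin{equation}\label{eq:adm}
\E\big[\mu^{\otimes2}\{(\gamma_1,\gamma_2):(\cL,\gamma_1,\gamma_2)\text{ is admissible}\}\,\big|\,\text{the loops of }\cC\big]\ge ch_x .
\end{equation}
We work under this conditioning, and set $z_1=y-\frac r8e$ and $z_2=y+\frac r8e$.

Suppose first that $r$ is large. If $c_4$ is small, Lemma~\ref{L:thick} applies to the fresh loops at $z_1$, with $s=r/(100C_1)$. After exploring the clusters of the vertices in $B(z_1,s)$, it applies again at $z_2$. The loops left after both explorations are dominated by a full soup. By \eqref{eq:cross} and the Harris inequality, with probability at least $c$ they form no cluster of diameter above $r/50$ meeting $B(x,2r)$. Thus, with probability at least $c$, condition (a) holds and there are fresh clusters
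\[
K_i\subset B(z_i,r/100),\qquad |K_i|\ge cr^{d_f},\qquad \capa(K_i)\ge cr^\nu\qquad(i=1,2).
\]
These constants do not depend on $c_4$. Let $Y$ be the sum of $\capa(\cC_z^+)$ over the vertices $z\in\Lambda_y$ for which $\cC_z$ is fresh and has diameter at most $r$. By \eqref{eq:cross}, its conditional mean is at most $Cr^{d+\nu/2}$. By Markov's inequality, we may add the requirement $Y\le C'r^{d+\nu/2}$ and still retain probability at least $c$.

Fix such a configuration. By \eqref{eq:muLB}, the loops $\gamma_2$ whose vertices lie in $B(y,r/4)$ and which visit both $K_1$ and $K_2$ have measure at least $c$. They belong to $\Gamma_y$. By \eqref{eq:muUB}, those meeting $\cC$ have measure at most $Cc_4$. Again by \eqref{eq:muUB}, the number of vertices in the fresh clusters met by $\gamma_2$ has integral at most $Cr^{-\nu}Y\le Cr^{d_f}$ over this set of loops. So, for $c_4$ small and $C_2$ large, a set of loops $\gamma_2$ of measure at least $c$ avoids $\cC$ and meets fresh clusters with at most $C_2r^{d_f}$ vertices in total.

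Similarly, the loops $\gamma_1$ whose vertices lie in $B(x,r)$ and which visit both $\cC\cap\Lambda_x$ and $K_1$ have measure at least $ch_x$. They avoid $K_2$. We now set $r=8\lfloor(m/C_2)^{1/d_f}/8\rfloor$. For $c_3$ and $c_4$ small, all these pairs $(\gamma_1,\gamma_2)$ are admissible. This proves \eqref{eq:adm} when $m$ exceeds some constant $m_0$.

For $m\le m_0$ we set $r=200$. We decrease $c_3$ and $c_4$ so that $c_3m_0\le1$ and $c_4r^\nu<\capa(\{0\})$. Then $\cC$ has no vertex in $\Lambda_y$. With probability at least $c$, all fresh clusters meeting $B(x,2r)$ have diameter at most $\frac14$. Let $\gamma_1$ go back and forth along a self-avoiding lattice path in $B(x,r)$ which starts in $\cC\cap\Lambda_x$ and ends with the segment $[z_1,y]$. Let $\gamma_2$ go back and forth along $[z_1,y+e]$. Require that neither loop goes beyond the midpoint of any other edge. If $h_x>0$, such pairs have measure at least $c$. They are admissible with $K_1=\cC_y$, and the only vertex counted in (d) is $y+e$. This completes the proof of \eqref{eq:adm}.
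\end{proof}

\section{The scaling function}\label{S:scaling}

In this section we prove Theorem~\ref{T:scaling} and, at the end, Corollary~\ref{C:free}. The missing ingredient is the joint convergence of volume and capacity. Let $\Q_L=L^{\nu/2}\Q$, and write $\Q_L[\,\cdot\,]$ for integration against this measure.

\begin{prop}\label{P:weak}
For every $v\ge0$ and every continuous $\psi$ with compact support in $(0,\infty)$, the quantity
\begin{equation}\label{eq:weak}
\Q_L\big[\psi(L^{-d_f}|\cC|)\exp\{-vL^{-\nu}\Theta\}\big]
\end{equation}
converges as $L\to\infty$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T:scaling}]
Let $f_n(z)=n^{1+\sigma}p_a(n)$, where $a=zn^{-\sigma}$. For $\eps<\frac12$, let $\psi_\eps\ge0$ be continuous, supported in $[1-\eps,1+\eps]$ and of integral $1$. By Theorem~\ref{T:smooth} with $j=0$ and $j=1$,
\begin{equation}\label{eq:average}
\limsup_{n\to\infty}\Big|f_n(z)-n^\sigma\sum_k\psi_\eps(k/n)p_a(k)\Big|\le C\eps .
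\end{equation}
By \eqref{eq:tilt}, the second term is one half of \eqref{eq:weak} with $L=n^{1/d_f}$ and $v=z^2/2$, so it converges. As $\eps$ is arbitrary, $f_n(z)$ has a limit $f(z)$.

By \eqref{eq:tilt}, $f_n$ is a convex and non-increasing function of $z^2$. Hence so is $f$, which is therefore continuous away from $0$. The tail bound for $\Theta$ gives $\E[1-e^{-a^2\Theta/2}]\le C|a|$. So \eqref{eq:average} implies $f(0)-f(z)\le C\eps+C\|\psi_\eps\|_\infty|z|$, and $f$ is also continuous at $0$.

Monotone functions with a continuous limit converge locally uniformly. By Theorem~\ref{T:smooth}, all the $f_n$ satisfy the upper bound in \eqref{eq:fbounds}. This proves \eqref{eq:main} and that upper bound.

Finally, fix $z$ and let $a=zn^{-\sigma}$. By \eqref{eq:main} and monotonicity, $p_a(k)\le k^{-1-\sigma}(f(z)+o(1))$ as $n\to\infty$, uniformly in $k\ge n$. Summing over $k\geq n$ and comparing with \eqref{eq:tailLB} gives the lower bound in \eqref{eq:fbounds}.
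\end{proof}

We now state the two results from \cite{CD2,DPR6} that we need. Let $[x]$ be the vertex closest to $x\in\R^d$. By \cite[Theorem 1.6]{CD2}, for $k\ge3$ and distinct $x_1,\dots,x_k\in\R^d$,
\begin{equation}\label{eq:kpoint}
\lim_{L\to\infty}L^{k\nu/2}\,\Q\big([Lx_1],\dots,[Lx_k]\text{ lie in one cluster}\big)\quad\text{exists.}
\end{equation}
For $k=2$ this follows from \eqref{eq:lupu}. The second result is a special case of \cite[Theorem 1.1]{DPR6}, applied to $\varphi$ and $-\varphi$. For $x\in\Z^d$, $s\in(0,c)$ and $r\ge C/s$, with probability at least $1-Cs^c$,
\begin{equation}\label{eq:macro}
\begin{array}{c}
\text{every component of diameter at least $r/2$ of the graph formed by the edges}\\
\text{of $B(x,r)$ that are covered by a cluster has at least $(sr)^{d_f}$ vertices.}
\end{array}
\end{equation}

Given $L$, call a cluster $K$ \emph{$(\delta,\eta,\eps)$-solid} if
\begin{itemize}
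\item[(i)] $|K\cap B(z,\delta L)|\ge\eta L^{d_f}$ for every vertex $z\in K$, and
\item[(ii)] $P_x(H_K=\infty)\le\eps$ for every vertex $x$ within distance $10\delta L$ of $K$.
\end{itemize}
The capacity of a solid cluster can be read off from the coarse distribution of its volume. The next lemma shows that macroscopic clusters are solid.

\begin{lem}\label{L:solid}
For all $A\ge1$ and $\eps>0$ there are $\delta,\eta>0$ such that, for all large $L$, with probability at least $1-\eps$, every cluster $K\subset B(0,AL)$ with $\diam K\ge L/A$ is $(\delta,\eta,\eps)$-solid.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{P:weak}]
Constants in this proof may depend on $\psi$. Fix $w>0$ with $\operatorname{supp}\psi\subset[w,\infty)$, and let $\eps\in(0,\frac12)$. By \eqref{eq:tail}, $\Q_L(|\cC|\ge wL^{d_f})\le C$. By \eqref{eq:cross}, \eqref{eq:lupu} and Markov's inequality, we can fix $A\geq1$ such that, for large $L$,
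\[
\Q_L\big(\cC\not\subset B(0,AL)\big)+\Q_L\big(|\cC\cap B(0,L/A)|\ge wL^{d_f}\big)\le CA^{-\nu/2}+CA^{-2}\le\eps .
\]
Apply Lemma~\ref{L:solid} with parameters $2A$ and $\eps'\le\eps$, and let $F$ be its exceptional event. Let $F_x$ be the event that $\cC_x\subset B(x,AL)$, $\diam\cC_x\ge L/A$, $|\cC_x|\ge wL^{d_f}$ and $\cC_x$ is not $(\delta,\eta,\eps')$-solid. Then
\[
\sum_{x\in B(0,L)\cap\Z^d}1_{F_x}\le (wL^{d_f})^{-1}S_{B(0,2AL)}1_F .
\]
By translation invariance, Cauchy--Schwarz and Lemma~\ref{L:mom}, $\Q_L(F_0)\le C(A)\sqrt{\eps'}$. This is at most $\eps$ for small $\eps'$. Hence, outside a set of $\Q_L$-measure $2\eps$, we have $\cC\subset B(0,AL)$, and $\cC$ is $(\delta,\eta,\eps)$-solid whenever $|\cC|\geq wL^{d_f}$.

Partition $\R^d$ into half-open cubes $b$ of side $\delta$, and keep those which meet $B(0,A)$. Let $X=(X_b)_b$ with $X_b=L^{-d_f}|\cC\cap Lb|$, and let $\|X\|=\sum_bX_b$. We claim that the finite measures
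\[
\pi_L=\Q_L\big[\,\|X\|\,;X\in\cdot\,\big]
\]
converge weakly to some measure $\pi$.

Indeed, a moment of $\pi_L$ of total degree $2k$ is an integral of the quantity in \eqref{eq:kpoint} for $2k+2$ points. One of these points is the origin, and the others range over a bounded region. By \eqref{eq:wick} and Wick's formula, the integrand is at most $C^{k+1}$ times the sum over pairings of $\prod|x_i-x_j|^{-\nu}$. This bound is locally integrable. So the moments of even degree converge by dominated convergence, and their limits are at most $(C(A)(k+1))^{k+1}$. After multiplying $X$ by one independent fair sign, all moments converge and they determine their limit. Since $X$ has non-negative coordinates, the claim follows.

Choose $\eta'\in(0,3^{-d}\eta)$ such that $\pi(X_b=\eta')=0$ for all $b$. Let $U(X)$ be the union of the closed $3\delta$-neighborhoods of the cubes with $X_b>\eta'$. Suppose that $\cC\subset B(0,AL)$ is solid and that $L$ is large. By (i), $\cC^+\subset LU(X)$. Every point of $LU(X)$ is within distance $4\delta L$ of $\cC$, so (ii) gives
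\[
(1-\eps)\capa(LU(X))\le\capa(\cC)\le\Theta\le\capa(LU(X)).
\]
The set $U(X)$ takes finitely many values $U$, each a finite union of closed cubes. For each of them, $L^{-\nu}\capa(LU)$ converges to a fixed multiple $\operatorname{Cap}(U)$ of the Newtonian capacity. Therefore, for large $L$, \eqref{eq:weak} is within $C\eps$ of
\[
\Q_L\big[\psi(\|X\|)\exp\{-v\operatorname{Cap}(U(X))\}\big].
\]
This is the $\pi_L$-integral of a bounded function which is continuous $\pi$-almost everywhere, so it converges. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

To prove Lemma~\ref{L:solid}, we show that a cluster is very unlikely to have small capacity at many scales around a point. The argument adapts the obstacle method of \cite[Sections 2 and 4]{DPR3}. A thin cluster must avoid a dense set of obstacles, and \eqref{eq:lupu} turns this into a killing estimate for the random walk. Our obstacles are local clusters, and we place them at all scales.

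\begin{lem}\label{L:obst}
For every $M\ge1$ there is $\zeta>0$ with the following property. Let $z\in\Z^d$, $s_0\ge C(M)$, $s_j=4^js_0$ and $J\ge1$. Call a cluster $K$ \emph{thin} if $\capa(K\cap B(z,s_j))<\zeta s_j^\nu$ for at least half of the indices $j\in\{1,\dots,J\}$. Then, for all vertices $x\in B(z,s_0)$ and $y\notin B(z,4s_J)$,
\[
\Q(x\leftrightarrow y,\ \cC_x\text{ is thin})\le C2^{-MJ}|x-y|^{-\nu}.
\]
\end{lem}

\begin{proof}
Fix the set $I$ of indices at which the capacity is small, so that $\#I\ge J/2$. There are at most $2^J$ choices for $I$. Let $k$ be a large integer. For $j\in I$, tile $B(z,s_j)\setminus B(z,s_j/2)$ by cubes $b$ of side $\ell_j=s_j/(20k)$. The soups $\cL_b$ of loops contained in the interior of $b$ are independent. Call a cluster of $\cL_b$ \emph{big} if its capacity is at least $c_5\ell_j^\nu$. By Lemma~\ref{L:thick}, we can fix $c_5>0$ so that each $\cL_b$ has a big cluster with probability at least $c$.

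Let $\mathcal O$ be the union of all big clusters, let $O$ be the complement of its closure, and set $\zeta=c_5(20k)^{-\nu}$. If $\cC_x$ meets a big cluster, then it contains that cluster. So, on the event of interest, $x$ and $y$ are connected by loops which avoid $\mathcal O$.

Apply the Markov property in each $\cL_b$ to each possible set of vertices covered by big clusters. This shows that, given $\mathcal O$, the loops avoiding $\mathcal O$ form a soup in $O$, conditioned on the absence of further big clusters. That event is decreasing. The vertices $x$ and $y$ are at distance greater than $1$ from $\mathcal O$. Hence, by the Harris inequality and \eqref{eq:lupu}, the conditional probability of the connection is at most
\[
Cg_O(x,y)\le C|x-y|^{-\nu}P_x\big(T_{B(z,s_J)}<H_{\mathcal O}\big).
\]

We now average over $\mathcal O$. For $j\in I$ and $1\le i\le k$, stop the walk when it exits $B(z,s_j/2+8i\ell_j)$, and consider the cube $b$ in which it stands. These cubes are all different. By \eqref{eq:hit}, with probability at least $c$ over both $\cL_b$ and the walk, the walk hits a big cluster of $\cL_b$ before moving distance $2\ell_j$. This happens before the next stopping time. By independence and the strong Markov property, the averaged survival probability is at most $(1-c)^{kJ/2}$. It remains to choose $k$ with $(1-c)^{k/2}\le2^{-M-1}$.
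\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:solid}]
Let $\delta$ be small and $r=\delta L$. Cover $B(0,AL)$ by at most $C(A/\delta)^d$ balls $B(z,r/8)$ centered at vertices. Apply \eqref{eq:macro} in each ball $B(z,r/2)$ with $s=\delta^{C_3}$, where $C_3$ is a large constant. With probability at least $1-C(A)\delta$, all the clusters in the statement then satisfy (i) with $\eta=(\delta^{C_3+1}/2)^{d_f}$.

For each center $z$, apply Lemma~\ref{L:obst} with $s_0=12r$ and the largest $J$ such that $4^J\le\delta^{-1/2}$. Let $K$ be a cluster as in the statement which satisfies (i) and has a vertex in $B(z,r/8)$. Then $K$ has at least $\eta L^{d_f}$ vertices in $B(z,s_0)$. It has at least as many at distance $L/(4A)>4s_J$ or more from $z$. Counting pairs of such vertices and using Markov's inequality, we find that the probability that some such $K$ is thin is at most
\[
C(A)\,\frac{2^{-MJ}L^{2d-\nu}}{\eta^2L^{d+2}}\le C(A,M)\,\delta^{M/4}\eta^{-2}.
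\]
We fix $M=M(d)$ so large that the sum of these bounds over all centers is at most $C(A)\delta$.

Suppose now that $K$ is not thin around $z$. Apply \eqref{eq:hit} successively at the scales $s_1,\dots,s_J$. A walk started in $B(z,s_0)$ then avoids $K$ with probability at most $(1-c\zeta)^{J/2}$, which is below $\eps$ for small $\delta$. Every vertex within distance $10r$ of $K$ lies in $B(z,s_0)$ for some center $z$ such that $K$ has a vertex in $B(z,r/8)$. This proves (ii).
\end{proof}

We finish with the free energy.

\begin{proof}[Proof of Corollary~\ref{C:free}]
Let $G(t)=\frac12\E[\,|\cC|^{-1};\Theta>t]$. We first show that
\begin{equation}\label{eq:G}
G(t)\asymp(1+t)^{-d/\nu},\qquad t\ge0 .
\end{equation}
It suffices to consider $t=L^\nu$ with $L$ large. If $\Theta>t$, then $\diam\cC\ge cL$. Let $b=B(0,c'L)$. By translation invariance, $|b|\,G(t)$ is at most the expected number of clusters of diameter at least $cL$ which contain a vertex of $b$. Explore the clusters of these vertices one at a time. For small $c'$, by \eqref{eq:cross} and the Markov property, each further such cluster exists with conditional probability at most $\frac12$. Hence $G(t)\le CL^{-d}$.

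Conversely, by \eqref{eq:tail}, for each $n$ there is $n'\in[n,Cn]$ with $\Q(n'/2\le|\cC|\le2n')\ge cn^{-\sigma}$. By Lemma~\ref{L:volcap}, with its parameter $t$ equal to a large constant, the same bound holds with the extra requirement $\Theta>cn^{\nu/d_f}$. Thus $G(cn^{\nu/d_f})\ge cn^{-1-\sigma}=cn^{-d/d_f}$, and \eqref{eq:G} follows.

By \eqref{eq:tilt}, $\kappa(a)=\frac12\E[\,|\cC|^{-1}e^{-u\Theta}]$ with $u=a^2/2$. By \eqref{eq:G}, $\E[\Theta^q/|\cC|]$ is finite for $0\le q<d/\nu$. Since $|\partial_a^je^{-a^2\Theta/2}|\le C(j)\Theta^{j/2}$, the function $\kappa$ is of class $C^j$ for $j<2d/\nu$.

Let $k=\lceil d/\nu\rceil\ge2$, and define
\[
P(a)=\frac12\sum_{i<k}\frac{(-u)^i}{i!}\E\big[\Theta^i/|\cC|\big],\qquad \phi(x)=(-1)^k\Big(e^{-x}-\sum_{i<k}\frac{(-x)^i}{i!}\Big).
\]
We have $\phi(0)=0$ and $\phi'(x)\asymp x^{k-1}\wedge x^{k-2}$ for $x>0$. Therefore
\[
(-1)^k\big(\kappa(a)-P(a)\big)=\int_0^\infty u\phi'(ut)G(t)\,dt\asymp u^k\int_0^{1/u}t^{k-1}G(t)\,dt+u^{k-1}\int_{1/u}^\infty t^{k-2}G(t)\,dt .
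\]
By \eqref{eq:G}, this is of order $u^k\log(1/u)$ when $d\in\{3,4\}$, since then $k=d/\nu$. It is of order $u^{5/3}$ when $d=5$. This proves \eqref{eq:free}. Finally, \eqref{eq:free} is incompatible with a Taylor expansion of order $j\ge2d/\nu$ at $0$, so $\kappa$ is not $j$ times differentiable there.
\end{proof}

\end{document}
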